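\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Nm}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\Wt}{\widetilde{\mathcal W}}
\newcommand{\Zab}{\mathbb Z^{\rm ab}}
\newcommand{\Hh}{\widehat H}
\newcommand{\ee}{\mathbf e}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Cyclic base change of discrete series]{Cyclic base change of discrete series of reductive $p$-adic groups and Tate cohomology of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field $F$. Let $E/F$ be a cyclic extension whose degree is prime to $p$, to the order of the Weyl group, and to the splitting degree of the quasi-split form of $G$. We prove that every discrete series representation of $G(F)$ has a base change, namely a unique Galois invariant discrete series representation of $G(E)$ related to it, up to a sign, by Shintani's character identity. All invariant discrete series arise in this way, and for semisimple $G$ the correspondence is a bijection. For any $G$ and any cyclic extension of prime degree $l\neq p$, we also show that Shintani's identity determines the Euler characteristic of the Tate cohomology of every lattice in the base change: it is given by the Frobenius twist of the mod-$l$ reduction of the original representation.
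\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a finite extension of $\mathbb Q_p$, let $G$ be a connected reductive group over $F$, and let $E/F$ be a cyclic extension of degree $d$ with Galois group $\Gamma$. Functoriality predicts a base change lifting from representations of $G(F)$ to $\Gamma$-invariant representations of $G(E)$. For ${\rm GL}_n$ it was constructed by Arthur and Clozel \cite{AC}, and it is characterised by Shintani's identity between a character and a twisted character. When $d$ is a prime $l\ne p$, Treumann and Venkatesh \cite{TV} proposed that, modulo $l$, base change is undone by Tate cohomology. After the depth-zero work of Ronchetti \cite{Ron}, Nadimpalli and Dhar \cite{ND,DN1} confirmed this for generic representations of ${\rm GL}_n$, using Whittaker lattices. For a general group one first has to construct the base change. In this article we do so for the whole discrete series, under a condition on $d$, and then we compute the Tate cohomology in the Grothendieck group.

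We need some notation to state the results. Let $W$ be the absolute Weyl group of $G$, let $F_G$ be the splitting field of the quasi-split inner form of $G$, and put $w_G=|W|\,[F_G:F]$. Our hypothesis is
\begin{equation}\tag{H}
d\ \text{ is prime to }\ p\,w_G .
\end{equation}
Let $\sigma$ generate $\Gamma$. An element $x$ of the coset $G(E)\sigma\subset G(E)\rtimes\Gamma$ is called \emph{regular} if $x^d\in G(E)$ is strongly regular semisimple. Under (H), the element $x^d$ is then conjugate to an element $\Nm x$ of $G(F)$, unique up to $G(F)$-conjugacy (Proposition \ref{norm}). Let $\nu_G:G\to A_G'$ be the maximal split torus quotient of $G$. We write $\Theta_V$ for the character of a complex representation $V$.

\begin{theorem}\label{main}
Assume {\rm (H)}. Let $\pi$ be an irreducible essentially square-integrable representation of $G(F)$. There is a unique irreducible essentially square-integrable representation $\Pi$ of $G(E)$ which has an extension to $G(E)\rtimes\Gamma$ such that, for a sign $\epsilon$,
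\begin{equation}\label{shintani}
\Theta_\Pi(x)=\epsilon\,\Theta_\pi(\Nm x)
\end{equation}
for every generator $\sigma$ of $\Gamma$ and every regular $x\in G(E)\sigma$. Moreover:
\begin{enumerate}
\item Every $\Gamma$-invariant irreducible essentially square-integrable representation of $G(E)$ is obtained. The fibres of $\pi\mapsto\Pi$ are the orbits under twisting by the characters of $A_G'(F)/N_{E/F}A_G'(E)$. In particular, the map is bijective when $G$ is semisimple.
\item $\Pi$ is cuspidal if and only if $\pi$ is, and the cuspidal support of $\Pi$ is the base change of that of $\pi$.
\item The identity \eqref{shintani} is preserved by Jacquet functors and by parabolic induction. Every $\Gamma$-invariant irreducible tempered representation of $G(E)$ is a summand of a representation induced from the base change of a discrete series representation of a Levi subgroup.
\end{enumerate}
\end{theorem}

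Some remarks on the scope are in order. The group need not be quasi-split or tamely ramified, $\pi$ need not be generic or cuspidal, $p$ may divide $|W|$, and $E/F$ may be ramified. We use no local Langlands correspondence and no construction of cuspidal representations. Some condition on $d$ is necessary: for ${\rm GL}_d$ the base change of a cuspidal representation need not be square-integrable. We do not claim that (H) is optimal. We expect $\epsilon=1$, but do not prove it. When a representation induced from the discrete series is reducible, we lift it as a whole and do not match its summands.

The second result does not need (H). Let $d=l$ be a prime different from $p$, and identify $\mathbb C$ with $\overline{\mathbb Q}_l$. Let $\mathcal O$ be the ring of integers of an extension of $\mathbb Q_l^{\rm ur}$ of finite degree $v$. We write $r_l(\pi)$ for the semisimplified mod-$l$ reduction of an integral representation, and $r_l(\pi)^{(l)}$ for its Frobenius twist.

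\begin{theorem}\label{tate}
Let $G$ be any connected reductive group. Let $\pi$ and $\Pi$ be integral representations of finite length of $G(F)$ and $G(E)\rtimes\Gamma$. Suppose that, for a sign $\epsilon$, we have $\Theta_\Pi(h\sigma)=\epsilon\,\Theta_\pi(h^l)$ for all generators $\sigma$ and all $h\in G(F)$ with $h^l$ strongly regular. Then, for every $G(E)\rtimes\Gamma$-stable $\mathcal O$-lattice $\mathcal L$ in $\Pi$,
\[
[\Hh^0(\Gamma,\mathcal L)]-[\Hh^1(\Gamma,\mathcal L)]=\epsilon\, v\,[r_l(\pi)^{(l)}].
\]
\end{theorem}

The identity means that each irreducible mod-$l$ representation of $G(F)$ has the same multiplicity on both sides. (For finiteness of length of Tate cohomology, see \cite{DN2}.) It applies to the integral pairs of Theorem \ref{main}. By \cite{AC} it also applies, with $\epsilon=1$, to all integral tempered representations of ${\rm GL}_n(F)$ and all $l\neq p$. In that case every constituent of $r_l(\pi)^{(l)}$, generic or not, occurs in $\Hh^0$ of every stable lattice.

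For general groups the closest earlier results are the following. Twisted endoscopy \cite{Ar96,MW} lifts a stable virtual character to some complex linear combination of twisted characters. Feng \cite{Fe} proves that the constituents of Tate cohomology have the expected Fargues--Scholze parameters, and that mod-$l$ lifts exist at the level of semisimple parameters. Cotner and Feng \cite{CF} construct explicit lifts of Yu's cuspidal representations along unramified extensions of large prime degree, and of toral representations along further extensions. Their lifts are identified through parameters. Adler and Lansky \cite{AL} treat ${\rm U}(2,1)$ in depth zero. The relation between Tate cohomology and Shintani descent for finite groups is studied in \cite{Ron,Cot}.

We now outline the proof of Theorem \ref{main}. The model is Kawanaka's method for finite groups \cite{Kaw}: one shows by Brauer's induction theorem that the lift of a character is integral, and an integral vector of norm one is irreducible. Endoscopy shows that $\Theta_\pi\circ\Nm$ is a finite combination of twisted elliptic characters, of norm one. Brauer's theorem, applied to compact open subgroups, gives integrality. At the primes dividing the ramification index we also need a comparison with Jacquet modules, which comes from a vanishing of Tate cohomology.

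The main difficulty has no analogue for finite groups. A virtual character of elliptic norm one with integral elliptic pairings need not be a discrete series character. An example is $\frac12(\pi^+-\pi^-)$, where $\pi^+\oplus\pi^-$ is a reducible unitary principal series of ${\rm SL}_2$. We exclude such vectors by a general criterion (Theorem \ref{criterion}). Its proof decomposes a family of induced representations under the finite subgroups of a crystallographic group of intertwining operators, and applies a theorem of Bartels and L\"uck \cite{BL} to the pieces.

Section \ref{prelim} contains preliminaries, and Section \ref{normsec} constructs the norm map. In Section \ref{ellsec} we review elliptic characters and transfer them. Integrality is proved in Section \ref{intsec}, and the criterion in Section \ref{critsec}. The two theorems are proved in Sections \ref{mainsec} and \ref{tatesec}.

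\section{Preliminaries}\label{prelim}
\subsection{}
We assume (H) until Section \ref{tatesec}. It then holds for all Levi subgroups of $G$. We fix a generator $\sigma$ of $\Gamma$, and write $e$ for the ramification index of $E/F$. The field $F$ contains the $e$-th roots of unity.

Let $n$ be prime to $p$. An \emph{$n$-element} or \emph{$n$-group} is one whose order divides a power of $n$. An \emph{$n'$-element} or \emph{$n'$-group} is a compact one of pro-order prime to $n$. A compact element of a $p$-adic Lie group is uniquely a commuting product of an $n$-element and an $n'$-element. Compact groups and their cosets carry the invariant probability measure, and $\ee_J$ is the idempotent of a compact group $J$. For a parabolic subgroup $P=MU$, we write $i_P$ for normalised induction, and $V_P$ and $V_U$ for the normalised and unnormalised Jacquet modules. Characters and twisted characters are locally integrable functions \cite{Cl}. We put $\Zab=\mathbb Z[\mu_\infty]$.

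\subsection{Tori}
Every subtorus $T$ of $G$ is split by a Galois extension of degree dividing $w_G$. Let $A_T$ be its maximal split subtorus, and $N:T(E)\to T(F)$ the norm.

\begin{lemma}\label{tori}
Let $T$ be a torus split by a Galois extension $F'/F$ of degree prime to $d$.
\begin{enumerate}
\item $A_T$ is the maximal $E$-split subtorus of $T$. We have $H^1(\Gamma,T(E))=0$ and, functorially, $T(F)/NT(E)\simeq X_*(A_T)\otimes\Gamma$. The map $H^1(F,T)\to H^1(E,T)$ is bijective.
\item The $d$-elements of $T(E)$ of order prime to $e$ form a cohomologically trivial finite $\Gamma$-module. The $e$-elements of $T(F)$ lie in $A_T(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have ${\rm Gal}(F'E/F)=\Gamma\times\Omega$ with $\Omega={\rm Gal}(F'/F)$, and taking $\Omega$-invariants commutes with Tate cohomology of $\Gamma$. Apply this to $T(F'E)=X_*(T)\otimes(F'E)^\times$, and use Hilbert's theorem 90 and local class field theory. Both $H^1(F,T)$ and $H^1(E,T)$ are isomorphic to $\Hh^{-1}(\Omega,X_*(T))$, and restriction is injective because this group has order prime to $d$. This proves (1).

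Let $l$ be a prime dividing $d$. If $l\nmid e$, the Sylow $l$-subgroup of $\Gamma$ acts faithfully on the residue field of $F'E$, so $\mu_{l^\infty}(F'E)$ is cohomologically trivial. If $l\mid e$, then $\mu_{l^\infty}(F')=\mu_{l^\infty}(F)$. Tensoring with $X_*(T)$ and taking $\Omega$-invariants gives (2).
\end{proof}

\begin{lemma}\label{finite}
Let $B\subset G(F)$ be a nilpotent $d$-group. Its centraliser $L=C_G(B)$ is connected reductive, and $B$ lies in the connected centre of $L$.
\end{lemma}
\begin{proof}
The group $B$ normalises a maximal torus over $\overline F$ \cite[II.5]{SpSt}, and lies in it because $|B|$ is prime to $|W|$. For $t\in B$, the component group of $C_G(t)$ is a subquotient of $W$ killed by the order of $t$ \cite[II.4]{SpSt}, so it is trivial. By induction $L$ is connected. The component group of its centre is killed by $|W|$.
\end{proof}

\subsection{Levi subgroups}\label{levi}
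By Kneser's theorem, the simply connected cover of the derived group of a minimal Levi subgroup is a product of restrictions of scalars of groups ${\rm SL}_1(D)$. The degrees of the fields and division algebras involved divide $w_G$, so this group stays anisotropic over $E$. With Lemma \ref{tori}, this shows that $G$ has the same relative root system and standard parabolic subgroups over $E$ and over $F$. For a Levi subgroup $M$, the space $\mathfrak a_M$ and the group $W(M)=N_G(M)(F)/M(F)$ are therefore unchanged over $E$, and $\Gamma$ acts trivially on them. The order of $W(M)$ divides $|W|$.

Let $A_M$ be the split centre of $M$. The isogeny $A_M\to A_M'$ has degree prime to $d$. Indeed, the two cocharacter lattices are the invariants and the torsion-free coinvariants of a lattice under a group of order $w_M$.

\subsection{The centre}\label{centre}
Put $A=A_G$. Let $Z\subset A(F)$ be generated by the $d$-elements and by the values of all cocharacters at a fixed uniformiser. For a Levi subgroup $M$ put
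\[
\bar M_F=M(F)/Z,\qquad \bar M_E=M(E)/Z,\qquad M^+=\bar M_E\rtimes\Gamma .
\]
The map $\nu_G$ is injective on $Z$, and $A_G'(F)/\nu_G(Z)$ is a $d'$-group. Hence the $d$-elements of $\bar G_F$ are those of $(\ker\nu_G)(F)$, and the centraliser in $\bar G_F$ of such an element $t$ is $C_G(t)(F)/Z$.

We fix a character $\omega$ of $A(F)$ and put $\omega_E=\omega\circ N$. Twisting $\pi$ by $\eta\circ\nu_G$ and $\Pi$ by $\eta\circ N\circ\nu_G$ preserves \eqref{shintani}. So we may and do assume that $\omega$ is trivial on $Z$. It then has finite order.

\subsection{Two lemmas on characters}
These do not use (H).

\begin{lemma}\label{average}
Let $J$ be an open $n'$-subgroup of a $p$-adic Lie group. Let $s$ and $y$ be commuting elements normalising $J$, where $s$ is an $n$-element and $y$ acts on $J$ by an automorphism of pro-order prime to $n$. If $\Theta$ is a $J$-conjugation invariant function on $syJ$, either integrable or non-negative, then
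\[
\int_J\Theta(syj)\,dj=\int_{J^s}\Theta(syj)\,dj .
\]
The $n$-th power map $yJ^s\to y^nJ^s$ is a measure preserving bijection.
\end{lemma}
\begin{proof}
By passage to the limit we may work in a finite semidirect product in which $y$ has order prime to $n$. The $n$-part of an element of $syJ$ is $J$-conjugate to $s$, by the Schur--Zassenhaus theorem. So all fibres of the map $J\times J^s\to syJ$, $(g,j)\mapsto g\,syj\,g^{-1}$, have $|J^s|$ elements. Finally, the $n$-th power map permutes the group $J^s\langle y\rangle$.
\end{proof}

\begin{lemma}\label{jacquet}
Let $V$ and $V'$ be linear combinations of finite length representations of $G(F)$ and $G(E)\rtimes\Gamma$. Let $P=MU$ be a parabolic $F$-subgroup, and let $x\in M(E)\sigma$ be regular with $x^d\in M(F)$. Suppose that $\Theta_{V'}(zx)=\Theta_V((zx)^d)$ whenever $z\in A_M(F)$ and $zx$ is regular. Then $\Theta_{V'_U}(x)=\Theta_{V_U}(x^d)$, and likewise for the normalised Jacquet modules.
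\end{lemma}
\begin{proof}
Let $z$ strictly contract $U$. By Casselman's theorem and its twisted version \cite{Cas,Rog}, the identity holds with $z^kx$ in place of $x$ for all large $k$. Both sides are finite sums of exponentials in $k$, so it holds for $k=0$. The modulus of $x$ on $U(E)$ equals that of $x^d$ on $U(F)$.
\end{proof}

\section{The norm map}\label{normsec}
A regular $x\in G(E)\sigma$ is \emph{elliptic} if its centraliser in $G(E)$ is compact modulo $A(F)$. The set of elliptic classes modulo $A(E)$ carries the usual measure, and so does the set of regular elliptic classes of $G(F)$ modulo $A(F)$. In the chart $t\mapsto tx$, with $t$ in the centraliser of $x$ modulo $A(F)$, it is the Weyl discriminant times the probability measure in $t$. We scale both measures to have mass one. They give inner products $\langle\ ,\ \rangle$ on class functions transforming by $\omega_E$ and by $\omega$.

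\begin{proposition}\label{norm}
For regular $x\in G(E)\sigma$, the element $x^d$ is $G(E)$-conjugate to an element $\Nm x\in G(F)$, unique up to $G(F)$-conjugacy. If $T=C_G(\Nm x)$, then $x$ is conjugate to an element of $T(E)\sigma$ whose $d$-th power is $\Nm x$. The map $\Nm$ is injective on conjugacy classes. It induces a measure preserving bijection between the two sets of elliptic classes above.
\end{proposition}
\begin{proof}
The geometric conjugacy class $\mathcal C$ of $x^d$ is defined over $F$, since $\sigma(x^d)$ is conjugate to $x^d$. It is homogeneous under $G_{\rm sc}$, and the stabilisers are tori with a canonical $F$-form $T_1$. As $H^1(F,G_{\rm sc})$ is trivial, $\mathcal C(F)$ is non-empty if and only if the class in $H^2(F,T_1)$ of the gerbe $[\mathcal C/G_{\rm sc}]$ vanishes. This class is killed by $d$. If $T_0$ is a maximal $F$-torus of $G$, then $\mathcal C\cap T_0$ is a $W$-torsor over the splitting field of $T_0$. So $\mathcal C$ also has a point of degree prime to $d$, and the class vanishes.

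For $K=F$ or $E$ we now have $\mathcal C(K)/G_{\rm sc}(K)=H^1(K,T_1)$. By Lemma \ref{tori}, every $G(E)$-class in $\mathcal C(E)$ meets $G(F)$. If $x=\delta\sigma$ and $x^d\in G(F)$, then $\delta$ commutes with $x^d$. Thus $\delta\in T(E)$ and $x^d=N\delta$. Uniqueness and injectivity follow from $H^1(\Gamma,T(E))=0$.

For an elliptic torus $T$, the map $A(F)/NA(E)\to T(F)/NT(E)$ is bijective by Lemma \ref{tori}. This gives the bijection on elliptic classes. In the charts, $\Nm$ is $t\mapsto t^d$, and $d$ is a unit. The discriminants agree because
\begin{equation}\label{det}
{\det}_F(1-x\mid\mathfrak v\otimes_FE)={\det}_F(1-x^d\mid\mathfrak v)
\end{equation}
for every $F$-rational representation $\mathfrak v$ of $T$.
\end{proof}

\begin{lemma}\label{standard}
Every $d$-element of $G^+$ lying in $\bar G_E\sigma$ is conjugate to an element $s=a\sigma$, where $t=Na\in G(F)$ and $a$ lies in the connected centre of $L=C_G(t)$. The $d'$-elements commuting with $s$ lie in $L(F)/Z$, and $(sy)^d=ty^d$ for $y\in L(F)$.
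\end{lemma}
\begin{proof}
Let $s$ be such a $d$-element. Choose a topologically unipotent $u$ commuting with $s$ such that $su$ is regular. After conjugation, $su\in T(E)\sigma$ for a maximal $F$-torus $T$. Then $s\in T(E)\sigma$, since $s$ is a limit of powers of $su$. Lift $s$ to $G(E)\sigma$ and put $t=s^d$. By Lemma \ref{finite}, $t$ lies in the connected centre $S\subset T$ of $L$. The map $S(F)/NS(E)\to T(F)/NT(E)$ is injective by Lemma \ref{tori}. Hence $t=Na$ with $a\in S(E)$, and $s$ is conjugate to $a\sigma$.

The centraliser of $a\sigma$ in $G(E)$ lies in $L(E)$, so it equals $L(F)$. Commutators with $a\sigma$ define a homomorphism from the centraliser in $\bar G_E$ to $Z$, and this is trivial on $d'$-elements.
\end{proof}

\section{Review of elliptic characters and their transfer}\label{ellsec}
Subsections \ref{families} and \ref{packets} also apply to $G(F)$ itself. One replaces $E$ by $F$ and $\Gamma$ by the trivial group, and keeps the integer $d$.

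\subsection{Families of induced representations}\label{families}
Let $P=MU$ be standard. Let $\tau$ be a $\Gamma$-invariant discrete series representation of $\bar M_E$ on which $A(E)$ acts by $\omega_E$, and extend it to $M^+$. Let $\Lambda$ be the image of $M(E)$ in $\mathfrak a_M/\mathfrak a_G$. Put $X=\Hom(\Lambda,\mathbb C^\times)$, with maximal compact subgroup $X_u$. For $\chi\in X$, the representation $I(\chi)=i_P(\tau\chi)$ is a representation of $G^+$. We fix one pair $(M,\tau)$ in each class modulo conjugation and twisting by $X_u$.

Let $\W$ be the finite group of transformations $\chi\mapsto\chi_0\,w_0(\chi)$ of $X$, where $w_0\in W(M)$, $\chi_0\in X$ and $w_0\tau\simeq\tau\chi_0$. Its order is prime to $d$, because the image of $A_M(E)$ in $\Lambda$ has index prime to $d$. For $w\in\W$, let $\det(1-w)$ be the determinant of $1-w_0$ on $\Lambda$. We call $w$ \emph{elliptic} if this is non-zero.

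By \cite[Theorem 2.1]{Ar89} there are normalised intertwining operators $R_w(\chi):I(\chi)\to I(w\chi)$ for $G(E)$. They are rational in $\chi$, and regular and unitary on $X_u$. With Weyl representatives taken in a special maximal compact subgroup, they are multiplicative in $w$ up to constants of absolute value one. By the theorems of Harish-Chandra and Silberger \cite[\S2]{Ar93}, for $\chi,\chi'\in X_u$ the operators $R_w(\chi)$ with $w\chi=\chi'$ span $\Hom_{G(E)}(I(\chi),I(\chi'))$.

These operators commute with $\sigma$. Indeed, by generic irreducibility $\sigma R_w\sigma^{-1}=c_wR_w$ for a rational function $c_w$ with $c_w^d=1$. So $w\mapsto c_w$ is a homomorphism $\W\to\mu_d$, and it is trivial. Hence each irreducible summand of $I(\chi)$, for $\chi\in X_u$, has a preferred extension to $G^+$, and all $G(E)$-maps between these representations commute with $\sigma$.

\subsection{Elliptic packets}\label{packets}
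Let $\chi\in X_u$. Suppose that its stabiliser $\W_\chi$ contains an elliptic element, and that $R_w(\chi)$ is not scalar for any $w\neq1$ in $\W_\chi$. We then call the set of summands of $I(\chi)$ an \emph{elliptic packet}. In this case $\W_\chi\subset W(M)$ is the $R$-group, and $\Pi\mapsto\Hom(I(\chi),\Pi)$ is a bijection from the packet onto the simple modules of a twisted group algebra of $\W_\chi$. Let $\theta_\Pi$ be the character of this module.

For a finite combination $m=\sum m_\Pi\Pi$ of members of elliptic packets, put $m_\chi=\sum_{\Pi\subset I(\chi)}m_\Pi\theta_\Pi$. Let $\Theta_m$ be the function $\sum m_\Pi\Theta_\Pi$ on $\bar G_E\sigma$. Let $D_E$ be the space of those $m$ for which every $m_\chi$ is supported on elliptic elements. The corresponding space for $G(F)$ is $D_F$.

The functions $\Theta_m$ with $m\in D_E$ are the twisted elliptic tempered virtual characters of \cite[\S2]{Wa18} with the given central character. Indeed, those are attached to discrete series $\tau$ fixed by $w_0\sigma$ with $w_0$ elliptic. As $w_0$ and $\sigma$ commute and have coprime orders, each of them fixes $\tau$.

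By the orthogonality relations \cite[\S6]{Ar93}, \cite[\S7.3]{Wa18}, different packets are orthogonal, and within a packet
\begin{equation}\label{orth}
\langle\Theta_\Pi,\Theta_{\Pi'}\rangle=\frac1{|\W_\chi|}\sum_{w\in\W_\chi}\det(1-w)\,\theta_\Pi(w)\overline{\theta_{\Pi'}(w)} .
\end{equation}
Our scaling of the measure is the correct one, since the twisted Steinberg character has absolute value one on the elliptic set. We record four consequences.
\begin{enumerate}
\item[(E1)] An element of $D_E$ is determined by its values on the elliptic set, and each $\Theta_\Pi$ agrees there with an element of $D_E$.
\item[(E2)] The matrix \eqref{orth} has integer entries, and its image is $D_E$. So $D_E$ and its inner product are defined over $\mathbb Q$ in the coordinates $m_\Pi$.
\item[(E3)] $\langle\Theta_\Pi,\Theta_\Pi\rangle\le2^{\dim G}$.
\item[(E4)] If $m\in D_E$ and all $\langle\Theta_m,\Theta_\Pi\rangle$ lie in $\Zab$, then all $m_\Pi$ lie in $\Zab[1/w_G]$.
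\end{enumerate}
For (E4), note that the class function equal to $\det(1-w)^{-1}$ on elliptic elements, and to zero elsewhere, is a $\mathbb Z[1/w_G]$-combination of characters of $\W_\chi$. We also use that $D_F$ is dense among the square-integrable functions on elliptic classes which transform by $\omega$ \cite{Kaz}, \cite[\S5]{Ar93}.

\subsection{Transfer}
\begin{proposition}\label{transfer}
For $m\in D_F$ there is a unique $m'\in D_E$ with $\Theta_{m'}=\Theta_m\circ\Nm$ on all regular elements. The map $m\mapsto m'$ is an isometry.
\end{proposition}
\begin{proof}
Only existence needs proof, and for this the normalisation of $\omega$ plays no role. There is a $z$-extension of $G$ which splits over the splitting field of a maximal torus of $G$, and it satisfies (H). By inflation we may thus assume that $G_{\rm der}$ is simply connected.

We use two theorems. The elliptic tempered virtual characters of $G(F)$ are spanned by the transfers of stable elliptic tempered virtual characters $\Sigma$ of elliptic endoscopic data $(H,{}^LH,s,\eta)$ \cite[Theorems 6.1 and 6.2]{Ar96}. The transfer of such a $\Sigma$ from an elliptic twisted endoscopic datum is a twisted elliptic tempered virtual character \cite[XI.4]{MW}.

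We may take $s$ to be a Galois invariant element of the centre of $\widehat H$. It then lies in $\widehat T^{\,{\rm Gal}(\overline F/F)}$ for an elliptic maximal torus $T$. The identity component of this group is central in $\widehat G$, and its component group is dual to $H^1(F,T)$. So we may take $s$ of finite order prime to $d$. Let $s_1$ be the power of $s$ with $s_1^d=s$.

Put $R={\rm Res}_{E/F}G$, with the automorphism $\theta$ given by $\sigma$. The element $\tilde s=(s_1,\dots,s_1)$ of $\widehat R=\widehat G^d$ and the composite ${}^LH\to{}^LG\to{}^LR$ make $H$ an elliptic endoscopic datum for $(R,\theta)$. An element $\gamma_H$ corresponds to $x$ exactly when it corresponds to $\Nm x$. By the Weyl integration formula, each of the two transfers of $\Sigma$ is, up to a constant, the sum over these $\gamma_H$ of $\Sigma(\gamma_H)$ times the transfer factor and a ratio of discriminants. In view of \eqref{det}, it suffices to show that the relative transfer factor of $(\gamma_H,x;\bar\gamma_H,\bar x)$ equals that of $(\gamma_H,\Nm x;\bar\gamma_H,\Nm\bar x)$.

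We compute both by the formulas of \cite[Chapter 4]{KS}, with the same sign conventions; compare \cite{Kot}. Take $x=\delta\sigma$ and $\bar x=\bar\delta\sigma$ with $\delta\in T(E)$ and $\bar\delta\in\bar T(E)$, for maximal $F$-tori $T$ and $\bar T$. For $R$ use the inner twist and admissible embeddings obtained from those of $G$ by restriction of scalars. All elements of $R_{\rm sc}(\overline F)=G_{\rm sc}(\overline F)^d$ which enter these choices are then diagonal, hence fixed by $\theta$. The restricted roots are the roots $\alpha$ of $T$, all of type $R_1$, and we use the same $a$-data and $\chi$-data on both sides.

The factors $\Delta_I$ agree, since $R_{\rm sc}^\theta=G_{\rm sc}$ and the product of the components of $\tilde s$ is $s$. The factors $\Delta_{II}$ and $\Delta_{IV}$ agree, since $(N\alpha)(\delta)=\alpha(N\delta)$.

The factor $\Delta_{III}$ pairs a hypercocycle $(V,D)$ of a complex of tori $U_R\xrightarrow{1-\theta}S_R$ with a dual hypercocycle $(\mathbf a_R,s_{U_R})$. Here $U_R$ and $S_R$ are the restrictions of scalars of the tori $U_G$ and $S_G$ used for $G$. By our choices, $V$ is the diagonal image of the cocycle $V_G$, the element $D=(\delta,\bar\delta^{-1})$ is $F$-rational, and $\mathbf a_R$ is the diagonal image of $\mathbf a_G$. So $(V,D)$ is the product of the hypercocycles $(V,1)$ and $(1,D)$. The first contributes the Tate--Nakayama pairing of $V_G$ with the product of the components of $s_{U_R}$, which is $s_{U_G}$. The second contributes the Langlands pairing of $D$ with $\mathbf a_R$. This is the pairing of $ND$ with $\mathbf a_G$, because the diagonal map is dual to the norm. These are the two terms of $\Delta_{III}$ for $G$.
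\end{proof}

\section{Tate cohomology and integrality of characters}\label{intsec}
\subsection{}
Let $\langle c\rangle$ be cyclic of prime order $l$, acting on a module $Y$, and put $N_c=1+c+\dots+c^{l-1}$. Then $\Hh^0(Y)=\ker(1-c)/N_cY$ and $\Hh^1(Y)=\ker N_c/(1-c)Y$. An endomorphism of the form $\sum_ic^ibc^{-i}$ acts by zero on both groups. If $Y$ is free of finite rank over a ring $\mathcal O$ as in the introduction, then
\begin{equation}\label{herbrand}
{\rm length}\,\Hh^0(Y)-{\rm length}\,\Hh^1(Y)=\frac v{l-1}\sum_{i=1}^{l-1}\tr(c^i\mid Y).
\end{equation}
Indeed, by Herbrand's lemma the left side depends only on $Y[1/l]$. After enlarging $\mathcal O$ one reduces to rank one, where the formula is immediate.

\subsection{Integrality away from $d$}
Let $\Theta$ be a locally integrable class function on $\bar G_E\sigma$. We call it \emph{integral on sections} if
\[
\int_Q\Theta(sy)\psi(y)\,dy\in\Zab
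\]
for every $d$-element $s\in\bar G_E\sigma$, every open $d'$-subgroup $Q$ of its centraliser, and every linear character $\psi$ of $Q$. This definition and the next lemma also apply to $\bar G_F$, with $\Gamma$ trivial, and to Levi subgroups.

\begin{lemma}\label{sections}
The character of a finite length representation of $G^+$ is integral on sections. Suppose that $\Theta$ is integral on sections. Then for every compact open $K\subset G^+$ meeting $\bar G_E\sigma$, and every character $\psi$ of $K$, the mean of $\Theta\psi$ over $K\cap\bar G_E\sigma$ lies in $\Zab[1/d]$.
\end{lemma}
\begin{proof}
Given $s$, $Q$ and $\psi$, choose an open pro-$p$ subgroup $J$ normalised by $s$ and $Q$, with $J^s\subset\ker\psi$. By Lemma \ref{average} for the group $JQ$, the integral is the trace of $s$ on the $\psi^{-1}$-eigenspace of $JQ$. This proves the first assertion.

For the second, Brauer's induction theorem and Frobenius reciprocity let us assume that $\psi$ is linear and that $K$ is nilpotent modulo an open normal pro-$p$ subgroup. Then $K=Q\rtimes B$, with $Q$ a $d'$-group and $B$ a $d$-group. By Lemma \ref{average}, the mean is the average over $s\in B\cap\bar G_E\sigma$ of $\psi(s)\int_{Q^s}\Theta(sy)\psi(y)\,dy$.
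\end{proof}

\begin{corollary}\label{liftsections}
If $\pi$ is a finite length representation of $\bar G_F$, then $\Theta_\pi\circ\Nm$ is integral on sections.
\end{corollary}
\begin{proof}
By Lemma \ref{standard} the integral is $\int_Q\Theta_\pi(ty^d)\psi(y)\,dy$. Substitute $y'=y^d$ and apply Lemma \ref{sections} to $\pi$.
\end{proof}

\subsection{Euler--Poincar\'e functions}\label{EP}
Let $V$ be a finite length representation of $\bar G_F$ with a central character. Schneider and Stuhler \cite[III.4]{SS} attach to it a function
\[
f_V=\sum_i\pm\,{\rm vol}(K_i)^{-1}\,\overline{\psi_i}\,1_{K_i}.
\]
Here the $K_i$ are finitely many facet stabilisers, and $\psi_i$ is a sign character times the character of $K_i$ on $V^{U_i}$, for small open normal pro-$p$ subgroups $U_i$. The regular orbital integrals of $f_V$ equal $\overline{\Theta_V}$ at elliptic elements and vanish elsewhere. The trace of $f_V$ on $V'$ is $\sum(-1)^j\dim\Ext^j(V,V')$. We extend the construction linearly in $V$.

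\subsection{Primes dividing the ramification index}
For each prime $l\mid e$ fix an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_l$. Let $\mathcal R(M)$ be the class of finite length representations of $\bar M_F$ with the following property. For the cuspidal support $(M_0,\tau_0)$ of any constituent, the character by which $A_{M_0}(F)$ acts on $\tau_0$
\begin{enumerate}
\item[(a)] takes values in the $l$-adic units for all $l\mid e$, and
\item[(b)] is trivial on $e$-elements.
\end{enumerate}
These classes are stable under induction and Jacquet functors. Their irreducible members are $l$-integral \cite[II.4]{Vig}.

\begin{lemma}\label{inR}
The members of the elliptic packets of $\bar G_F$ belong to $\mathcal R(G)$.
\end{lemma}
\begin{proof}
(a) The central character of $\tau\chi$ has finite order, since it is fixed by an elliptic element and $\omega$ has finite order. Let $M^\sharp$ be the quotient of $M(F)$ by a cocompact lattice in $A_M(F)$ on which this character is trivial. By \cite{BH} and Selberg's lemma, $M^\sharp$ has a torsion-free cocompact lattice $\Upsilon$. The Euler--Poincar\'e function $f$ of $\tau\chi$ is supported on compact elements. So its trace on $C^\infty(\Upsilon\backslash M^\sharp)$ is ${\rm vol}(\Upsilon\backslash M^\sharp)f(1)$. This is non-zero, as $f$ is a pseudo-coefficient and $f(1)$ is the formal degree. Hence an irreducible summand of this space has the same cuspidal support as $\tau\chi$. That summand is $l$-integral, since the integral-valued functions form a lattice. Its cuspidal support is then integral by \cite[Corollary 1.6]{DHKM}.

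(b) Let $l\mid e$ and $Y=X^*(A_{M_0}/A)$. The restriction of the central character of $\tau_0$ to $l$-elements is an element $\bar y$ of some $Y/l^kY$. Its stabiliser in $W(M_0)$ has order prime to $l$. If $\bar y\neq0$, the stabiliser therefore fixes a non-zero vector of $Y$, and lies in the Weyl group of a proper Levi subgroup $L\supset M_0$. The same then holds for the stabiliser of the inertial class of $\tau_0$. By \cite{Roc}, every irreducible representation in this Bernstein component is induced from $L$. Its character vanishes on the elliptic set, which contradicts \eqref{orth}.
\end{proof}

\begin{proposition}\label{smith}
Let $l\mid e$ be a prime, and let $t\in G(F)$ be an $l$-element. Then $L=C_G(t)$ is a Levi subgroup and $t\in A_L(F)$. Let $P=LU$ be any parabolic subgroup with Levi factor $L$. For $V\in\mathcal R(G)$ and every $l'$-element $y\in\bar L_F$ with $ty$ regular,
\[
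\Theta_V(ty)=\Theta_{V_P}(y).
\]
The same holds with a Levi subgroup in place of $G$.
\end{proposition}
\begin{proof}
The first assertion follows from Lemmas \ref{tori} and \ref{finite}. We may assume that $L\neq G$, and that $V$ is irreducible with an invariant $\mathcal O$-lattice $\mathcal L$, where $\mathcal O$ is large. Let $J=J^-J_LJ^+$ be a small Moy--Prasad subgroup at a point of the building of $L$ which is fixed by $y$ modulo the centre of $G$. It is normalised by $t$ and $y$. Let $V_0$ be the kernel of the surjection $V^J\to V_U^{J_L}$, and put $\mathcal L_0=\mathcal L\cap V_0$. By (b), $t$ acts trivially on the constituents of $V_P$. So it suffices to show that $\tr(ty\mid V_0)=0$.

Choose a contracting $z\in A_L(F)$ such that $U_1=z^{-1}J^+z$ satisfies $\ee_{U_1}V_0=0$. The operator $\ee_Jz\ee_J$ kills $V_0$, and by (a) its eigenvalues on $V^J/V_0$ are units. Fitting's lemma gives a projection ${\rm pr}:\mathcal L^J\to\mathcal L_0$ commuting with $t$ and $y$. On $\mathcal L_0$ we have
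\[
{\rm id}=-\sum_{u\in U_1/J^+,\ u\neq1}{\rm pr}\circ\ee_J\circ u .
\]
As $U^t=1$ and $U_1$ is pro-$p$, the element $t$ fixes no non-trivial coset $u$. Hence ${\rm id}=\sum_{i=0}^{l-1}t^ibt^{-i}$, where $b$ is an endomorphism of $\mathcal L_0$ commuting with $t^l$. The same holds on each eigenlattice $Y$ of $y$ in $\mathcal L_0$, since $Y$ is a direct summand.

For a root of unity $\zeta$, the Tate cohomology of $\zeta^{-1}t$ on $\ker(t^l-\zeta^l\mid Y)$ therefore vanishes. By \eqref{herbrand}, the multiplicity of $\zeta$ as an eigenvalue of $t$ on $Y$ depends only on $\zeta^l$. Thus $\tr(t\mid Y)=0$.
\end{proof}

\begin{corollary}\label{flat}
Let $V\in\mathcal R(G)$.
\begin{enumerate}
\item For an $e$-element $t\neq1$ of $\bar G_F$, the group $L=C_G(t)$ is a proper Levi subgroup. For some $P=LU$ independent of $V$, we have $\Theta_V(ty)=\Theta_{V_P}(y)$ for all $e'$-elements $y\in\bar L_F$ with $ty$ regular.
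\item There is a $\mathbb Z[1/w_G]$-combination $V^\flat$ of representations whose character equals $\Theta_V$ on the elliptic set, and vanishes on all compact elements which are not $e'$-elements.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), apply Proposition \ref{smith} one prime at a time. For (2) we may assume $e>1$. Write $V_1\sim V_2$ if the characters agree on $e'$-elements. Parabolic induction preserves this relation, by van Dijk's formula.

Up to $\sim$, the module $V_P$ depends only on the Levi factor $L$. Indeed, two adjacent parabolic subgroups with Levi factor $L$ lie in a parabolic subgroup $P_1$ in whose Levi factor $M$ the group $L$ is maximal. Then $L=C_M(t)$ for any $t\in A_L(F)\setminus A_M(F)$ of prime order $l\mid e$, and Proposition \ref{smith} applies to $V_{P_1}$.

Now let $P=LU$ be proper, with $\dim A_L$ as large as possible subject to $V_P\not\sim0$. Replace $V$ by $V-|W(L)|^{-1}i_P(V_P)$. By the geometric lemma and the preceding paragraph, the Jacquet modules for the conjugates of $L$ become $\sim0$. Those for the other Levi subgroups $L'$ with $\dim A_{L'}\ge\dim A_L$ are unchanged up to $\sim$. After finitely many steps all proper Jacquet modules are $\sim0$, and (1) gives the required vanishing.
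\end{proof}

\subsection{Integrality of elliptic pairings}
\begin{proposition}\label{pairing}
Let $\Pi$ and $\pi$ be members of elliptic packets of $\bar G_E$ and $\bar G_F$. Then $\langle\Theta_\Pi,\Theta_\pi\circ\Nm\rangle\in\Zab$.
\end{proposition}
\begin{proof}
By Lemma \ref{tori}, every elliptic element of $\bar G_F$ is an $e'$-element, and every strongly regular $e'$-element is a norm. Define a class function $\xi$ on $\bar G_F$ by $\xi(\Nm x)=\Theta_\Pi(x)$ on $e'$-elements, and by zero elsewhere. It is well defined modulo $Z$. Indeed, if $\Nm x'=z\Nm x$ with $z\in Z$, then $x'$ is conjugate to $ax$ with $a\in A(E)$ and $Na=z$, and $\omega_E(a)=1$.

Let $K\subset\bar G_F$ be compact open. It fixes a point $o$ of the reduced building. Let $J_E$ be a small Moy--Prasad subgroup of $G(E)$ at $o$, and put $J=J_E^\sigma$ and $\xi_J(g)=\int_J\xi(gj)\,dj$. Let $\xi'(g)$ be the value of $\xi_J$ at the $e'$-part of $g\in K/J$. We claim that \emph{$\xi'$ is a $\Zab$-combination of characters of $K/J$}.

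By Brauer's theorem it suffices to show that $\xi_J\psi$ has mean in $\Zab$ over each nilpotent $e'$-subgroup of $K/J$, for each linear character $\psi$ of that subgroup. Such a subgroup is the image of a product $B\times Q\subset K$, where $B$ is a nilpotent $d$-group of order prime to $e$, and $Q$ is a $d'$-group. Let $S$ be the connected centre of $L=C_G(B)$. Let $C\supset B$ be the group of $d$-elements of $S(E)$ of order prime to $e$. It commutes with $Q$. By \cite[Theorem 1.9]{PY}, the point $o$ comes from the building of $L$. So $C$ fixes $o$ and normalises $J_E$. We show that
\begin{equation}\label{level}
\tr(au\sigma\mid\Pi^{J_E})=\xi_J(Na\cdot u^d)\qquad(a\in C,\ Na\in B,\ u\in Q).
\end{equation}
Put $t=Na$. By Lemmas \ref{tori}(2) and \ref{finite}, we may conjugate $a\sigma$ by $C$ so that $a$ lies in the connected centre of $C_G(t)$. The centraliser of $a\sigma$ in $J_E$ is then $J^t$. By Lemma \ref{average}, the left side of \eqref{level} is
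\[
\int_{J^t}\Theta_\Pi(a\sigma uj)\,dj=\int_{J^t}\xi(t(uj)^d)\,dj=\int_{J^t}\xi(tu^dj)\,dj=\xi_J(tu^d).
\]
The same computation with absolute values shows that $\xi$ is locally integrable. The norm maps $C_B=\{a\in C:Na\in B\}$ onto $B$. By \eqref{level}, the mean of $\xi_J\psi$ is the trace of $\sigma$ on the subspace of $\Pi^{J_E}$ where $C_B\times Q$ acts by $(a,u)\mapsto\psi(Na\cdot u^d)^{-1}$. This proves the claim.

By Proposition \ref{norm} and the Weyl integration formula, the pairing equals $\int f_V\,\xi$, both for $V=\pi$ and for $V=\pi^\flat$. This is a signed sum of inner products of $\xi'1_{e'}$ with $\psi_i$ on groups $K_i/J$, where $1_{e'}$ is the characteristic function of the $e'$-elements.

By Brauer's theorem, $1_{e'}$ is a $\mathbb Z[1/e]$-combination of characters. So the choice $V=\pi$ shows that the pairing lies in $\Zab[1/e]$. For $V=\pi^\flat$, each $\psi_i$ is a $\mathbb Z[1/w_G]$-combination of characters which is supported on $e'$-elements, and the factor $1_{e'}$ can be dropped. So the pairing also lies in $\Zab[1/w_G]$. As $e$ and $w_G$ are coprime, it lies in $\Zab$.
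\end{proof}

\begin{corollary}\label{onto}
The map $D_F\to D_E$ of Proposition \ref{transfer} is bijective.
\end{corollary}
\begin{proof}
Fix a member $\Pi$ of an elliptic packet. Let $\pi_1,\dots,\pi_k$ lie in distinct elliptic packets of $\bar G_F$, with $c_i=\langle\Theta_\Pi,\Theta_{\pi_i}\circ\Nm\rangle\ne0$. Let $m_i\in D_E$ agree with $\Theta_{\pi_i}\circ\Nm$ on the elliptic set. Its coefficients lie in $\mathbb Q^{\rm ab}$, by Proposition \ref{pairing} and (E4).

Let $\alpha\in{\rm Gal}(\mathbb Q^{\rm ab}/\mathbb Q)$. By (E2), the $\alpha m_i$ are orthogonal, have the same norms as the $m_i$, and pair with $\Theta_\Pi$ to give $\alpha c_i$. Bessel's inequality and (E3) give $\sum_i|\alpha c_i|^2\le4^{\dim G}$. For a non-zero algebraic integer $c$, the average of $|\alpha c|^2$ is at least one. Hence $k\le4^{\dim G}$.

Thus $\Theta_\Pi\circ\Nm^{-1}$, on the elliptic set, is orthogonal to all but finitely many packets. By density it comes from $D_F$, and (E1) finishes the proof.
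\end{proof}

\section{A criterion for the discrete series}\label{critsec}
\begin{theorem}\label{criterion}
Let $m\in D_E$. Assume that $\langle\Theta_m,\Theta_m\rangle=1$, that $\langle\Theta_m,\Theta_\Pi\rangle\in\Zab$ for all members $\Pi$ of elliptic packets, and that $\Theta_m$ is integral on sections. Then $m=\zeta\Pi$, where $\Pi$ is a discrete series representation and $\zeta$ is a root of unity. The same holds for $D_F$.
\end{theorem}
\begin{proof}
The proof has four parts. We first bound the multiplicities of certain virtual representations of finite groups by the norm of $m$. We then express these multiplicities through Ext groups, deduce that they are algebraic integers, and conclude.

For an irreducible $\Pi$, let $\nu(\Pi)$ be the length, in a Weyl invariant metric, of the real part of the central character of its cuspidal support. Among the families $(M,\tau)$ of \ref{families} which meet the support of $m$, choose one with $\nu(\tau)$ maximal.

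\subsubsection*{Part 1: a crystallographic group}
Put $\mathcal E_0=i_P(\tau\otimes\mathbb C[X])$, the space of regular sections of the family $I(\chi)$. It is a finitely generated representation of $G^+$. Let $\Lambda\subset\mathbb C[X]^\times$ act on rational sections by multiplication, and let $\W$ act by $(w\phi)(w\chi)=R_w(\chi)\phi(\chi)$. This is a projective action of $\Wt=\Lambda\rtimes\W$ commuting with $G^+$. For an irreducible tempered $\Pi$, it induces a projective right action on the finite dimensional space
\[
V(\Pi)=\bigoplus_{\chi\in X_u}\Hom_{G(E)}(I(\chi),\Pi).
\]
For $\lambda\in\Lambda$ and $w\in\W$ put
\[
\widehat m(\lambda w)=\sum_\Pi m_\Pi\tr(\lambda w\mid V(\Pi))=\sum_{\chi\in X_u,\ w\chi=\chi}\chi(\lambda)\,m_\chi(w).
\]
This vanishes unless $w$ is elliptic. If $w$ is elliptic, its fixed points in $X_u$ form a torsor under the dual of $\Lambda/(1-w)\Lambda$, a group of order $\det(1-w)$. By \eqref{orth} and Parseval's identity, the contribution of our family to $\langle\Theta_m,\Theta_m\rangle$ is
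\[
\frac1{|\W|}\sum_{w\ {\rm ell}}\det(1-w)\sum_{w\chi=\chi}|m_\chi(w)|^2
=\frac1{|\W|}\sum_{w\ {\rm ell}}\ \sum_{\lambda\in\Lambda/(1-w)\Lambda}|\widehat m(\lambda w)|^2 .
\]
The group $\Wt$ acts on $\Lambda\otimes\mathbb R$ by affine maps, with finite stabilisers $\Wt_b$. An element $\lambda w$ with $w$ elliptic has exactly one fixed point $b$. The orbit of $b$ consists of $|\W|/|\Wt_b|$ classes modulo $\Lambda$. So the contribution equals
\begin{equation}\label{vertices}
\sum_{b\in(\Lambda\otimes\mathbb R)/\Wt}\ \frac1{|\Wt_b|}\sum_{g\in\Wt_b}|\widehat m(g)|^2 .
\end{equation}
(For affine Weyl groups this computation is due to Reeder \cite{Ree}.)

The number \eqref{vertices} is positive and at most one. Choose $b$ with a non-zero term, and write $\widehat m|_{\Wt_b}=\sum_\rho n_\rho\tr\rho$. Here $\rho$ runs over the irreducible projective representations with the given multiplier, and
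\[
n_\rho=\sum_\Pi m_\Pi\,[V(\Pi):\rho].
\]
By (E4) we have $n_\rho\in\Zab[1/w_G]$. By (E2), the formula \eqref{vertices} applies to all Galois conjugates of $m$, and these have norm one. Hence
\begin{equation}\label{bound}
\sum_\rho|\alpha n_\rho|^2\le1\qquad\text{for all }\alpha\in{\rm Gal}(\mathbb Q^{\rm ab}/\mathbb Q).
\end{equation}

\subsubsection*{Part 2: Ext groups}
Put $\mathcal E=\sum_{g\in\Wt_b}g\mathcal E_0$. It is a finitely generated representation of $G^+$, with actions of $\mathbb C[X]$ and $\Wt_b$ which commute with $G^+$. Let $\Pi$ belong to a packet which meets the support of $m$. We claim that
\begin{equation}\label{ext}
\Hom_{\bar G_E}(\mathcal E,\Pi)=V(\Pi),\qquad\Ext^j_{\bar G_E}(\mathcal E,\Pi)=0\quad(j>0).
\end{equation}

The Ext groups from $\mathcal E$, $\mathcal E_0$ or $\mathcal E/\mathcal E_0$ to $\Pi$ are finite dimensional $\mathbb C[X]$-modules. The Bernstein centre acts on these three representations through $\mathbb C[X]$. So the Ext groups are supported at points $\chi$ where $I(\chi)$ has the cuspidal support of $\Pi$. At such a point,
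\[
\nu(\tau)^2+\|{\rm Re}\,\chi\|^2=\nu(\Pi)^2\le\nu(\tau)^2,
\]
so $\chi\in X_u$. The operators $R_w$ are regular on $X_u$. Hence $\mathcal E/\mathcal E_0$ is killed by an element of $\mathbb C[X]$ with no zero on $X_u$, and we may replace $\mathcal E$ by $\mathcal E_0$ in \eqref{ext}.

Let $M^1$ be the kernel of $\bar M_E\to\Lambda$, and let $P^-$ be opposite to $P$. Bernstein's second adjointness gives
\[
\Ext^j_{\bar G_E}(\mathcal E_0,\Pi)=\Ext^j_{M^1}(\tau,\Pi_{P^-}).
\]
As this is supported on $X_u$, only the summand of $\Pi_{P^-}$ with unitary central exponents contributes. That summand is tempered \cite[III.3]{Wa03}. By Meyer's theorem \cite{Mey}, the higher Ext groups, with fixed central character, from a discrete series representation to a tempered representation vanish. The product of $M^1$ with a central lattice has finite index in $\bar M_E$, so the same holds for $M^1$. This proves the vanishing in \eqref{ext}.

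The space $V(\Pi)$ is the socle of the $\mathbb C[X]$-module $\Hom(\mathcal E_0,\Pi)$. So both vanish if $\Pi$ is outside our family. Suppose that $\Pi\subset I(\chi_0)$. The tempered part of $I(\chi_0)_{P^-}$ has the constituents $w_0(\tau\chi_0)$, for $w_0\in W(M)$ \cite[III]{Wa03}. By the vanishing just used,
\[
\dim\Hom(\mathcal E_0,I(\chi_0))=\#\{(w_0,\chi):w_0(\tau\chi_0)\simeq\tau\chi\}=|\W| .
\]
On the other hand, $\sum_\chi\dim\Hom(I(\chi),I(\chi_0))=|\W\chi_0|\,|\W_{\chi_0}|=|\W|$. So the socle is the whole module for each summand of $I(\chi_0)$. This proves \eqref{ext}.

\subsubsection*{Part 3: integrality}
Decompose $\mathcal E$ under $\Wt_b$, and let $\mathcal E_\rho$ be the multiplicity space of the dual of $\rho$. By \ref{families}, $\sigma$ acts trivially on $V(\Pi)$. So \eqref{ext} gives
\begin{equation}\label{euler}
n_\rho=\sum_\Pi m_\Pi\sum_j(-1)^j\tr\big(\sigma\mid\Ext^j_{\bar G_E}(\mathcal E_\rho,\Pi)\big).
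\end{equation}
By Bernstein's theorems, the finitely generated representation $\mathcal E_\rho$ of $G^+$ has a finite resolution by finitely generated projectives. The right side of \eqref{euler} depends only on the resulting class in $K_0$ of the Hecke algebra of $G^+$.

We now use \cite[Theorem 1.1]{BL}. If a group is, modulo a compact normal subgroup, a possibly disconnected reductive $p$-adic group, then this $K_0$ is generated over $\mathbb Z$ by representations compactly induced from compact open subgroups. The theorem applies to $G^+$, with the normal subgroup $A(E)/Z$.

Replace $\mathcal E_\rho$ in \eqref{euler} by the compact induction of a representation of $K$ with character $\psi$. The result is the mean of $\Theta_m\overline\psi$ over $K\cap\bar G_E\sigma$, or zero if this set is empty. So $n_\rho\in\Zab[1/d]$ by Lemma \ref{sections}. Since also $n_\rho\in\Zab[1/w_G]$, we get $n_\rho\in\Zab$.

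\subsubsection*{Part 4: conclusion}
Averaging \eqref{bound} over $\alpha$ shows that exactly one $n_\rho$ is non-zero. By Kronecker's theorem it is a root of unity. Hence $\widehat m(1)=n_\rho\dim\rho\neq0$, and the identity element of $\W$ is elliptic. This means that $M=G$. Then $m_\tau=n_\rho$, and $m=m_\tau\tau$ because $m$ has norm one.
\end{proof}

\section{Base change of the discrete series}\label{mainsec}
We prove Theorem \ref{main}, keeping the normalisation of \ref{centre}.

\subsection{Lifting}
Let $\pi$ be a discrete series representation on which $A(F)$ acts by $\omega$. By Proposition \ref{transfer}, $\Theta_\pi\circ\Nm=\Theta_m$ for some $m\in D_E$ of norm one. Proposition \ref{pairing} and Corollary \ref{liftsections} give the other hypotheses of Theorem \ref{criterion}. Thus $\Theta_\pi\circ\Nm=\zeta\,\Theta_\Pi$ on $G(E)\sigma$, with $\Pi$ in the discrete series and $\zeta$ a root of unity. The representation $\Pi$ is unique, by the linear independence of twisted characters.

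Let $k\in\widehat{\mathbb Z}^\times$, and let $\alpha_k$ raise roots of unity to the $k$-th power. An elliptic element $x$ is compact in $G^+$, and $\Theta_\Pi(x)$ is its trace on $\Pi^J$ for small $J$. So $\Theta_\Pi(x^k)=\alpha_k\Theta_\Pi(x)$, and likewise for $\pi$. Hence $\Theta_\pi\circ\Nm=\zeta^k\Theta_\Pi$ on the elliptic part of $G(E)\sigma^k$. By Proposition \ref{transfer} and (E1), applied to the generator $\sigma^k$, this holds on all regular elements of that coset.

Taking $k\equiv1\pmod d$ shows that $\zeta\in\mathbb Q(\mu_d)$. So $\zeta=\epsilon\zeta_0$ with $\epsilon=\pm1$ and $\zeta_0^d=1$. Twisting the extension of $\Pi$ by the character $\sigma\mapsto\zeta_0$ gives \eqref{shintani} for all generators.

\subsection{Descent}
Let $\Pi$ be $\Gamma$-invariant and essentially square-integrable. By Hilbert's theorem 90, $A(E)$ acts on it by $\omega\circ N$ for some $\omega$, which we normalise by twisting. By Corollary \ref{onto}, $\Theta_\Pi=\Theta_m\circ\Nm$ for some $m\in D_F$. This $m$ has norm one, and its pairings are integral by Proposition \ref{pairing}.

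We check that $\Theta_m$ is integral on sections. Write a $d$-element of $\bar G_F$ as $t=t_1t_2$, where $t_1$ is its $e$-part. Put $L=C_G(t_1)$, and take $P$ as in Corollary \ref{flat}, with $P=G$ if $t_1=1$. By Lemmas \ref{tori} and \ref{finite}, $t_2=Na$ for a $d$-element $a$ in the connected centre of $C_L(t_2)$. For a $d'$-element $y$ in general position in the centraliser of $t$, Corollary \ref{flat} and Lemma \ref{jacquet} give
\[
\Theta_m(ty^d)=\Theta_{m_P}(t_2y^d)=\Theta_{\Pi_P}(a\sigma y).
\]
Lemma \ref{sections}, applied to the representation $\Pi_P$ of $L^+$, gives the required integrality. By Theorem \ref{criterion}, $m=\zeta\pi$ with $\pi$ in the discrete series, and $\Pi$ is the lift of $\pi$.

For fixed $\omega$ the lifting is injective, since the transfer is an isometry. Two characters $\omega$ with the same $\omega_E$ differ by a character of $A(F)/NA(E)$, and this group is isomorphic to $A_G'(F)/NA_G'(E)$ by \ref{levi}. This proves (1).

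\subsection{Induction and Jacquet modules}
Compatibility with Jacquet functors is Lemma \ref{jacquet}. Let $x\in T(E)\sigma$ be regular. Its fixed points on $G(E)/P(E)$ are the $F$-rational conjugates of $P$ containing $T$. These are also the fixed points of $x^d$ on $G(F)/P(F)$. So van Dijk's formula and its twisted form \cite{HL} agree term by term, by \eqref{det}.

If a $\Gamma$-invariant irreducible tempered representation lies in $i_P\tau$ with $\tau$ in the discrete series, then $\tau$ is fixed by $w_0\sigma$ for some $w_0\in W(M)$. It is therefore fixed by $\sigma$, and it is a base change by (1). This proves (3).

Suppose that $\pi_P\neq0$. Its character does not vanish identically near $1$, where all strongly regular elements are norms. So $\Pi_P\neq0$. Thus $\pi$ is cuspidal if $\Pi$ is.

Conversely, embed $\Pi$ in $i_P\tau_0$ with $\tau_0$ cuspidal. As above, $\tau_0$ is $\Gamma$-invariant. We may choose an extension $\tau_0^+$ to $M^+$ and an embedding which is $G^+$-equivariant. Then $\tau_0^+$ occurs in $\Pi_P$, and by the geometric lemma all constituents of $\Pi_P$ are $W(M)$-conjugates of $\tau_0^+$. The stabiliser of $\tau_0$ in $W(M)$ has order prime to $d$, so it fixes $\tau_0^+$. Hence no other extension of $\tau_0$ occurs, and the twisted character of $\Pi_P$ is non-zero. So $\pi_P\neq0$, and $\Pi$ is cuspidal if $\pi$ is.

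Finally, take $P$ minimal with $\pi_P\neq0$. The constituents of $\pi_P$ are cuspidal. By (1), two of them with the same lift have the same character on norms. So no cancellation occurs in $\Theta_{\pi_P}\circ\Nm$, and all their lifts occur in $\Pi_P$. This proves (2), and completes the proof of Theorem \ref{main}.\qed

\section{Tate cohomology of lattices}\label{tatesec}
We drop (H), take $d=l$, and prove Theorem \ref{tate}. We compare Brauer characters, which were used for $p$-adic groups in \cite{Dat}.

\subsection{}\label{brauerhom}
Let $J_E\subset G(E)$ be a $\sigma$-stable open pro-$p$ subgroup, and put $J=J_E^\sigma$. Then $\ee_{J_E}$ acts on $\Hh^i(\mathcal L)$ as $\ee_J$; compare \cite[\S6]{TV}. Indeed, let $J'$ be a $\sigma$-stable open normal subgroup of $J_E$. The sum of the elements of $J_E/J'$ which are not fixed by $\sigma$ acts by zero on $\Hh^i(\mathcal L^{J'})$. The fixed elements form the image of $J$, and their number is congruent to $|J_E/J'|$ modulo $l$.

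It follows that $\Hh^i(\mathcal L)^J=\Hh^i(\mathcal L^{J_E})$, an $\mathcal O$-module of finite length. For $g\in G(F)$, the operator $\ee_{J_E}g\ee_{J_E}$ induces $\ee_Jg\ee_J$ on it.

\subsection{}\label{adapted}
Let $g\in G(F)$. Let $P=MU$ be the parabolic subgroup attached to $g$ by Deligne \cite{Del}: the element $g$ lies in $M(F)$, is compact modulo the centre of $M$, and strictly contracts $U$. Choose a point $o$ of the building of $M$ over $F$ which $g$ translates along $\mathfrak a_M$. Let $J_E$ be a Moy--Prasad subgroup of $G(E)$ at $o$ of positive depth. We call the pair $(g,J)$ \emph{adapted}. We have $J_E=J_E^-J_{E,M}J_E^+$, where $g$ normalises $J_{E,M}$, and $gJ_E^+g^{-1}\subset J_E^+$, and $g^{-1}J_E^-g\subset J_E^-$. The same holds for $J=J^-J_MJ^+$.

Let $Y$ be a smooth $\mathcal O[G(F)]$-module with $Y^J$ of finite length. Let $\beta(g,J;Y)$ be the sum of the Teichm\"uller lifts of the eigenvalues of $\ee_Jg\ee_J$ on $Y^J$, counted with multiplicity. Put $T_g=\ee_{J_E}g\ee_{J_E}$ and $k_n=l^{n!}$. Decompose $\mathcal L^{J_E}$ according to the residual eigenvalues of $T_g$, and apply \eqref{herbrand} to each summand. By \ref{brauerhom} we obtain, with an $l$-adic limit,
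\begin{equation}\label{limit}
\beta(g,J;\Hh^0(\mathcal L))-\beta(g,J;\Hh^1(\mathcal L))=\frac v{l-1}\sum_{i=1}^{l-1}\lim_{n\to\infty}\tr\big(T_g^{k_n}\sigma^i\mid\Pi^{J_E}\big).
\end{equation}

By Jacquet's lemma, the map $\Pi^{J_E}\to\Pi_U^{J_{E,M}}$ is surjective, carries $T_g$ to $g$, and has a kernel on which $T_g$ is nilpotent. The same holds for $\pi$. For large $n$, the element $h=g^{k_n}$ acts on $J_{E,M}$ by an automorphism of pro-order prime to $l$. Lemmas \ref{average} and \ref{jacquet} now give
\begin{align*}
\tr\big(T_g^{k_n}\sigma^i\mid\Pi^{J_E}\big)
&=\int_{J_M}\Theta_{\Pi_U}(hj\sigma^i)\,dj
=\epsilon\int_{J_M}\Theta_{\pi_U}\big((hj)^l\big)\,dj\\
&=\epsilon\tr\big(h^l\mid\pi_U^{J_M}\big)
=\epsilon\tr\big((\ee_Jg\ee_J)^{lk_n}\mid\pi^J\big).
\end{align*}
Hence the right side of \eqref{limit} is $\epsilon v\,\beta(g,J;r_l(\pi)^{(l)})$.

\subsection{}
For an irreducible $\overline{\mathbb F}_l$-representation $\rho$ of $G(F)$, let $a_\rho$ be the difference of its multiplicities on the two sides of the identity in Theorem \ref{tate}. We have shown that $\sum_\rho a_\rho\,\beta(g,J;\rho)=0$ for every adapted pair. Each of these sums is finite.

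Suppose that some $a_\rho$ is non-zero. Divide all the $a_\rho$ by the largest power of $l$ dividing them. Then the invariant $\overline{\mathbb F}_l$-valued distribution $\Phi=\sum a_\rho\tr\rho$ is non-zero, by the linear independence of characters. It vanishes on the coset $gJ$ for every adapted pair.

Every element of $gJ$ is $J$-conjugate to an element $g'$ of $gJ_M$. This follows by successive approximation along the Moy--Prasad filtration, since each such $g'$ contracts $J^+$ and its inverse contracts $J^-$. For every deeper Moy--Prasad subgroup $J'$ at $o$, the pair $(g',J')$ is adapted and $J'$ is normal in $J$. So $\Phi$ vanishes on every coset of $J'$ in $gJ$. Thus $\Phi$ vanishes in a neighbourhood of every $g\in G(F)$, a contradiction. This proves Theorem \ref{tate}.\qed

\end{document}
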